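\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\x}{\times}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[An h-principle for flat partial AHS-structures]{An h-principle for flat
partial AHS-structures and Levi-flat spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A partial AHS-structure is a smooth family of AHS-structures on the leaves of a
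foliation. Flat AHS-structures in the usual sense exist only on very special closed
manifolds. We prove that this rigidity disappears in positive codimension. In
codimension at least two, a partial AHS-structure of type $(G,P)$ on a closed manifold
is homotopic to a flat one as soon as the associated principal $G$-bundle admits a
flat partial connection. The same holds for taut, co-orientable foliations of
codimension one whose leaves have dimension at least four.

The result also covers real and complex projective structures. As an application,
every sphere of odd dimension carries a smooth foliation of codimension one by complex
manifolds, that is, a Levi-flat CR structure.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

Flat geometric structures on closed manifolds are rare. A flat Cartan geometry of type
$(G,P)$ on a simply connected manifold gives rise to a local diffeomorphism to $G/P$,
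so a closed, simply connected example has to be a covering of the homogeneous model.
For conformal structures this is Kuiper's theorem \cite{Kuiper}. If only translations
and dilations are allowed as changes of charts, then by \cite{Fried} any closed example
is finitely covered by a torus or by $S^{n-1}\x S^1$. On open manifolds, in contrast,
existence of flat structures is a question of homotopy theory, see \cite{Gromov}.

In \cite{CW}, A.~\v Cap and M.~A.~Wasilewicz introduced partial AHS-structures. These
are conformal, quaternionic, Grassmannian or similar structures on the leaves of a
foliation. They associated a canonical partial Cartan geometry to any such structure
and used it to construct partial BGG sequences, which are resolutions if the geometry
is flat. They also pointed out that the foliation may lead to new global phenomena.
The first global question is which closed manifolds carry flat partial structures. The
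examples known to us come from special constructions like fiber bundles, locally free
group actions, Reeb components and Legendrean foliations.

\medskip

In this article we show that flat partial structures are abundant. A flat partial
Cartan geometry of type $(G,P)$ induces a flat partial connection on the associated
principal $G$-bundle. Our main result, Theorem \ref{main}, says that up to homotopy
this is the only restriction in codimension at least two. It also applies to taut,
co-orientable foliations of codimension one and rank at least four. For instance, every
closed parallelizable manifold of dimension at least $n+2$ carries flat partial
AHS-structures of every type of rank $n$, and dimension $n+1$ suffices if $n\geq4$.

For the model $\mathbb CP^m$ the leaves are complex manifolds. Here the theorem answers
a well known question on foliations, namely whether the spheres $S^{2m+1}$ admit
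Levi-flat CR structures of hypersurface type. On $S^3$ one can use the Reeb foliation.
L.~Meersseman and A.~Verjovsky published a construction for $S^5$ in \cite{MV1}, but
later found that the manifold they had constructed is not a sphere \cite{MV3}. In
\cite{MV2} they showed that Lawson's foliation of $S^5$ admits no such structure. To our
knowledge, the question has remained open for all $m\geq2$. Corollary \ref{cor} gives a
positive answer for all $m$.

The closest earlier results are the h-principle of M.~Bertelson \cite{Bertelson} for
foliations that satisfy an openness condition, and the existence theorems for
foliations with contact leaves \cite{BEM, CPP} and with conformally symplectic leaves
\cite{BM}. The first does not apply to closed manifolds. The others concern structures
with infinite dimensional pseudogroups of automorphisms, whereas our proof uses only
translations and dilations.

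The proof has two parts. In Section \ref{2} we construct a developing map with
singularities, which are variants of the wrinkles of Y.~Eliashberg and N.~Mishachev
\cite{EM-wrinkling}. We arrange that, up to translations and dilations, they belong to
a finite list which depends only on $n$. The strategy of reducing to a finite list of
universal holes is taken from the work of Borman, Eliashberg and Murphy \cite{BEM} on
contact structures. Section \ref{3} contains the main new step. Applied to the members
of the list, the reduction expresses each of them in terms of finitely many further
members. This recursion never stops. However, we can realize it in a compact foliated
manifold, whose leaves branch like trees and whose holonomy contracts the transversal.
Such a piece absorbs singularities. We insert it into a given foliation using plugs in
the spirit of \cite{Wilson} and, in codimension one, Hirsch's foliation \cite{Hirsch}
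and a theorem of G.~Meigniez \cite{Meigniez}.

\section{Flat partial structures and their singularities}\label{2}

\subsection{Flat partial structures}\label{2.1}
All manifolds, maps and foliations are of class $C^\infty$, and $n\geq2$. We identify a
foliation of a manifold $M$ with its tangent distribution $F$, and denote its rank by
$n$ and its codimension by $k$. Let $H$ be the group of \textit{homotheties}
$y\mapsto\mu y+b$ of $\R^n$, where $\mu>0$.

By a \textit{model} we mean a connected homogeneous space $X=G/P$ of dimension $n$ of
one of two kinds. The first is $G=H$ and $X=\R^n$, and here we put $G_0=P=\R_+$. For the
second kind, the Lie algebra of $G$ is simple with a $|1|$-grading
$\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, and
$P=G_0\ltimes\exp(\mathfrak g_1)$ is a corresponding parabolic subgroup, see
\cite{book}. This includes the AHS-pairs of \cite{CW} as well as real and complex
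projective spaces. Complex groups are viewed as real groups. We factor by the kernel of
the action on $X$, so that $G_0\subset GL(n,\R)$ and $P$ has finitely many connected
components. The subalgebra $\mathfrak g_{-1}$ and the grading element generate a copy of
$H$ in $G$. Its orbit through the base point is an open subset $\R^n\subset X$, on which
it acts by homotheties.

\begin{definition}\label{def-flat}
A \textit{flat partial structure} of type $(G,P)$ on $(M,F)$ is a maximal atlas of smooth
maps $u_\alpha:U_\alpha\to X$ which restrict to local diffeomorphisms on the leaves and
satisfy $u_\alpha=g_{\alpha\beta}\cdot u_\beta$ for smooth functions
$g_{\alpha\beta}:U_\alpha\cap U_\beta\to G$ that are locally constant along the leaves.
For $G=H$ we speak of a \textit{homothety structure}.
\end{definition}

The $g_{\alpha\beta}$ define a principal $G$-bundle with a flat partial connection along
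$F$. The $u_\alpha$ define a reduction to $P$, on which this connection restricts to a
partial Cartan connection in the sense of \cite{CW} with vanishing curvature. By the
Frobenius theorem, every flat partial Cartan geometry arises in this way. The $G$-bundle
is isomorphic to $\mathcal G_0\x_{G_0}G$, where $\mathcal G_0$ is the underlying partial
$G_0$-structure. A homothety structure induces flat partial structures of all types of
rank $n$. Its underlying structure is a frame of $F$, defined up to a positive factor.

A \textit{homotopy} of partial $G_0$-structures is a path of rank $n$ distributions
endowed with $G_0$-structures. As usual in the existence theory for foliations, the
intermediate distributions are not required to be involutive.

Fix a principal $G$-bundle with a flat partial connection on $(M,F)$, and let $E\to M$
be the associated bundle with fiber $X$. Local trivializations that are parallel along
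$F$ will be called \textit{flat}. A \textit{formal solution} is a pair $(f,\Phi)$ of a
section $f$ of $E$ and an isomorphism $\Phi$ from $F$ to the pullback along $f$ of the
vertical bundle of $E$. It induces a partial $G_0$-structure. We call it
\textit{holonomic} where $\Phi$ equals the covariant derivative of $f$ along $F$. On an
open set on which this holds, the expressions for $f$ in flat trivializations define a
flat partial structure.

\subsection{The existence theorem}\label{2.2}
Recall that a foliation of codimension one is \textit{taut} if each leaf meets a closed
transversal. Our main result reads as follows.

\begin{thm}\label{main}
Let $G/P$ be a model of dimension $n\geq2$, and let $F$ be a foliation of rank $n$ and
codimension $k$ on a closed connected manifold $M$. Assume that either $k\geq2$, or that
$k=1$, $n\geq4$ and $F$ is co-orientable and taut. Let $\mathcal G_0$ be a partial
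$G_0$-structure on $(M,F)$ such that $\mathcal G_0\x_{G_0}G$ admits a flat partial
connection along $F$. Then $(F,\mathcal G_0)$ is homotopic to the partial $G_0$-structure
underlying a flat partial structure of type $(G,P)$.
\end{thm}

Thus for $k\geq2$, a homotopy class contains a flat partial structure if and only if it
contains a foliation along which the associated $G$-bundle admits a flat partial
connection. The proof will be completed in \S\ref{3.5}.

We will use two existence theorems for foliations on a closed connected manifold. By
Thurston's theorem \cite{Thurston}, any distribution of corank at least two with trivial
normal bundle is homotopic to a foliation. By Meigniez's theorem \cite{Meigniez}, in
dimension at least four any co-oriented hyperplane field is homotopic to a
\textit{minimal} foliation, i.e.\ one all of whose leaves are dense.

\begin{cor}\label{cor}
Let $X=G/P$ be a model and let $\xi$ be a distribution of rank $n$ and corank $k\geq1$
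on a closed connected manifold $M$, with $n\geq4$ if $k=1$. Suppose that $TM/\xi$ is
trivial and that $\xi\cong f^*TX$ for some map $f:M\to X$. Then $\xi$, with the induced
$G_0$-structure, is homotopic to a foliation with a flat partial structure of type
$(G,P)$. In particular:

(1) Every sphere $S^{2m+1}$ carries a foliation of codimension one by complex manifolds,
i.e.\ a Levi-flat CR structure. For $m\geq2$ it can be chosen to be homotopic to the
standard CR structure and to have leaves modelled on $\mathbb CP^m$.

(2) For $m\geq1$, the sphere $S^{4m+3}$ carries a flat partial quaternionic structure of
codimension three.

(3) Every closed parallelizable manifold of dimension at least $n+2$, or of dimension
$n+1\geq5$, carries flat partial structures of all types of rank $n$.
\end{cor}

\begin{proof}
By the two theorems just quoted, $\xi$ is homotopic to a foliation, which is minimal and
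hence taut if $k=1$. The $G$-bundle associated to the induced $G_0$-structure is
isomorphic to $f^*(G\x_PG)$. This is trivial, so Theorem \ref{main} applies. For (1) with
$m\geq2$ and for (2), take the horizontal distributions of the Hopf fibrations
$S^{2m+1}\to\mathbb CP^m$ and $S^{4m+3}\to\mathbb HP^m$. In (1), the changes of charts are
holomorphic on the leaves, so we obtain a smooth complex structure on $F$ that is
integrable along the leaves. On $S^3$, any complex structure on the tangent bundle of the
Reeb foliation will do. For (3), take $f$ constant.
\end{proof}

\subsection{Standard lenses}\label{2.3}
We next describe a finite list of singularities. Put $d=n-1$, $m=5^d$ and $\eta=1/(8m)$.
Number the elements of $\Z^d/5\Z^d$ by $1,\dots,m$, and call the number $c(v)$ of the class
of $v\in\Z^d$ its \textit{color}. Consider the Freudenthal triangulation of $\R^d$. It is
$\Z^d$-invariant with vertex set $\Z^d$, and the star $S$ of $0$ is a convex subset of
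$[-1,1]^d$. Let $\ph\geq0$ be a mollification of the barycentric coordinate of the vertex
$0$, so that $\sum_v\ph(y-v)=1$. For a color $c$, choose $v_c$ of that color and put
$$
q_c(y)=\mathrm{const}-\sum_{c(v)<c}\ph(y+v_c-v),\qquad q_c(0)=0 .
$$
Without mollification, $q_c$ would be linear on each simplex of $S$. Hence we can choose
the mollifier and a compact convex set $D_1\subset(-2,2)^d$ with
$\supp\ph\subset\Int D_1$ in such a way that for all $c$
\begin{equation}\label{cone}
|q_c(\mu y)-\mu q_c(y)|\leq\eta/10\qquad\text{for }y\in D_1,\ 0\leq\mu\leq1 .
\end{equation}

Fix $c$ and let $Z\subset\R^n$ be the set of all points $(y,q_c(y)+\eta s)$ with
$y\in[-2,2]^d$ and $|s|\leq1/2$. We use $(y,s)$ as coordinates on $Z$ and call
$\{s=-1/2\}$ its \textit{bottom}. Put $Z_1=\{y\in D_1,|s|\leq1/3\}$. Let $\beta_-$ and
$\beta_+$ be non-decreasing functions on $\R$ that pass from $0$ to $1$ within
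$[-\frac14,-\frac18]$ and $[\frac18,\frac14]$, respectively. For $a,b\in[0,1]$ define
$\ka_{a,b}:Z\to\R^n$ by
$$
\ka_{a,b}(y,s)=\big(y,\;q_c(y)+\eta s-a\ph(y)\beta_-(s)+b\ph(y)\beta_+(s)\big).
$$
This is an immersion outside of $\supp\ph\x[-\frac14,-\frac18]$. Choose a smooth closed ball
$O\subset\Int Z_1\cap\{s<0\}$ that contains this set in its interior. Choose an isotopy,
supported in $\Int Z_1$, from the identity to a diffeomorphism $\psi$ which maps a small
round ball centered at $0$ onto $O$. We put
$$
\ka_a=\ka_{a,0},\qquad \hat\ka_a=\ka_{1,1-a}\circ\psi .
$$
Further, let $w_r$, $r\in[0,1]$, be a smooth path that equals the identity for
$r\leq1/3$, then follows the isotopy, then runs through the maps $\ka_{a,a}\circ\psi$ from
$a=0$ to $a=1$, and is constant near $r=1$. The \textit{regularized differential} of
$\ka_a$ is obtained from $d\ka_a$ by omitting the term that contains $\beta_-'$. It is
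invertible everywhere.

Finally, fix $\delta>0$ with $9\sqrt d\,\delta<\eta$. Fix a finite set
$\mathcal A\subset O(n)$ such that each co-oriented hyperplane in $\R^n$ is the image under
some $A\in\mathcal A$ of an upward co-oriented graph of slope less than $\delta$. A
\textit{type} is a pair $j=(c,A)$. For each type, we conjugate the above data by $A$ and
by the dilation which turns the small round ball into the closed unit ball
$U\subset\R^n$. We keep the notation and add a superscript $j$ if necessary. The following
properties are immediate, with (d) following from \eqref{cone}.
\begin{itemize}
\item[(a)] $\ka_0=\id$. Each $\ka_a$ is an immersion outside of $Z_1$ and is the identity
near the bottom of $Z$.
\item[(b)] $w_r$ is the identity outside of $Z_1$, so it extends to $\R^n$. It is an
immersion on $\R^n\setminus\Int U$.
\item[(c)] $\hat\ka_0=w_1$. Each $\hat\ka_a$ is an immersion on $Z\setminus\Int U$, equals
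$w_1$ near $U$, and equals $\ka_a$ outside of $Z_1$.
\item[(d)] $U\subset\Int Z_1$, and $\mu Z_1\subset\Int Z$ for $0\leq\mu\leq1$.
\end{itemize}

In what follows, $B$ denotes a closed ball in $\R^k$ with coordinate $\tau$. For an
$n$-dimensional domain $Y$, an embedding $Y\x B\to M$ is called \textit{foliated} if it
maps each $Y\x\{\tau\}$ into a leaf.

\begin{definition}\label{def-lens}
A \textit{lens} of type $j$ over $B$ in a formal solution $(f,\Phi)$ consists of a
foliated embedding $Z\x B\to M$ and a smooth function $a:B\to[0,1]$ with support in
$\Int B$, such that the following hold in some flat trivialization near the image. The
section $f$ has values in $\R^n\subset X$. For $\tau$ near $\supp a$ we have
$f(\cdot,\tau)=\ka_{a(\tau)}$, and $\Phi$ is the regularized differential. For
$\tau\notin\supp a$, the formal solution is holonomic.
\end{definition}

Since $H\subset G$, it suffices to have $f(\cdot,\tau)=\ka_{a(\tau)}$ up to a homothety
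that depends smoothly on $\tau$. Observe also that an isotopy along the leaves shrinks a
lens into any given neighborhood of its \textit{core} $\{0\}\x B$. In general position
arguments we may therefore replace lenses by their cores.

\subsection{Reduction to standard lenses}\label{2.4}
We first treat families of graphs of small slope.

\begin{lemma}\label{lem-graph}
Let $\Pi=D\x[t_0,t_1]\x B$ for a closed ball $D\subset\R^d$, and let $A\in\mathcal A$.
Suppose that $z:\Pi\to\R$ satisfies $|\partial_yz|<\delta$ everywhere and $\partial_tz>0$
near $\partial\Pi$. Then there is a function $z'$, arbitrarily $C^0$-close to $z$ and equal
to $z$ near $\partial\Pi$, such that the family of maps $(y,t)\mapsto A(y,z'(y,t,\tau))$
has finitely many disjoint lenses in $\Int\Pi$, outside of which $\partial_tz'>0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Make the function increasing}: Choose a compact set $Y\subset\Int(D\x B)$, a
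compact interval $I\subset(t_0,t_1)$ and $\omega>0$ such that $\partial_tz\geq\omega$
unless $(y,\tau)\in Y$ and $t\in I$. Choose an integer $\ell>0$ with
$\partial_tz+\ell\omega/2>0$. Take a sequence of cutoff functions
$$
\rho^1_0,\dots,\rho^1_{m+1},\ \rho^2_0,\dots,\rho^2_{m+1},\ \dots,\
\rho^\ell_0,\dots,\rho^\ell_{m+1}:D\x B\to[0,1]
$$
with support in the interior, such that each of them equals $1$ near the support of the
next one, and the last equals $1$ near $Y$. Put $\theta^i=\frac12\rho^i_0-\rho^i_{m+1}$ and
$\theta=\sum_i\theta^i$. Then $\theta\leq1/2$ everywhere, and $\theta=-\ell/2$ on $Y$. Let
$\alpha(t)$ be zero near $t_0$ and constant near $t_1$, with $0\leq\alpha'\leq\omega$ and
$\alpha'=\omega$ on $I$. Then $z-\theta\alpha$ has positive $t$-derivative on all of $\Pi$.

\textbf{Step 2: Restore the boundary values}: We have to add $\alpha(t_1)\theta$ as $t$
runs from $t_0$ to $t_1$. Take a small $\ep>0$ such that $\alpha(t_1)/\ep$ is an integer.
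For $p=1,\dots,\alpha(t_1)/\ep$ we add $\ep\theta$ during a time interval of length
$\ep^2$ around a time at which $\alpha=(p-\frac12)\ep$. These intervals are disjoint for
small $\ep$. Each of them is divided into $\ell$ equal parts, and in the $i$th part we add
$\ep\theta^i$ as follows. We omit the index $i$ on the cutoff functions.

Divide the part into $m+1$ equal windows. On window number $c\leq m$, use an affine time
coordinate $s\in[-2,2]$ and add the function
\begin{equation}\label{window}
\ep\Big(\eta\rho_0(y,\tau)\gamma(s)-\sum_{c(v)=c}a_v(\tau)\ph(y/\ep-v)\beta_-(s)\Big),
\qquad a_v(\tau)=\rho_{c(v)}(\ep v,\tau).
\end{equation}
Here $\gamma$ is non-decreasing, equals $0$ near $-2$ and $4$ near $2$, and $\gamma'=1$ on
$[-1,1]$. The function \eqref{window} is extended to be independent of $t$ before and after
the window. After $m$ windows we have added
$\ep(\frac12\rho_0-\sum_va_v\ph(y/\ep-v))$. For small $\ep$ the sum equals $1$ on
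$\supp\rho_{m+1}$, so we have added at most $\ep\theta^i$. In the last window we add the
non-negative remainder, multiplied by a non-decreasing function of $t$ that passes from
$0$ to $1$.

The resulting function $\tilde z$ equals $z$ near $\partial\Pi$, and $\tilde z-z=O(\ep)$.
Apart from the terms that contain $\beta_-'$, we have only increased the $t$-derivative of
$z-\theta\alpha$.

\textbf{Step 3: Make the singularities standard}: Consider a window with number $c\leq m$
and a point $v$ of color $c$ for which $a_v$ is not identically zero. Put $y'=y/\ep-v$ and
consider the box $y'\in(-\frac52,\frac52)^d$, $|s|<1$. These boxes are pairwise disjoint.
If $\ep$ is small and $\tau$ is near $\supp a_v$, then $\rho_0=1$ on the box, and
$a_{v'}(\tau)=1$ for all $v'$ of smaller color that contribute there. Hence on the box
$$
\tilde z=b+\ep\big(q_c(y')+\eta s-a_v(\tau)\ph(y')\beta_-(s)\big).
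$$
Here $b$ is the sum of $z$, of a constant, of $((p-1)\ep-\alpha(t))\theta$, and of some of
the functions $\ep\theta^i$. Thus $|\partial_yb|\leq\delta+O(\ep)$ and
$\partial_sb=O(\ep^2)$. If $b_*(\tau)$ is the value of $b$ at the center of the box, then
$|b-b_*|\leq\frac52\sqrt d\,\delta\ep+O(\ep^2)$.

Take a cutoff function $\zeta(y',s)$ with compact support in the box, which equals $1$ on
$[-2,2]^d\x[-\frac12,\frac12]$ and satisfies $|\partial_s\zeta|\leq3$. Take a cutoff
function $\chi(\tau)$ which equals $1$ near $\supp a_v$ and is supported where the above
formula holds. We subtract $\chi\zeta(b-b_*)$ from $\tilde z$. This changes the
$s$-derivative by at most $\frac{15}2\sqrt d\,\delta\ep+O(\ep^2)<\eta\ep$. Hence the
derivative stays positive, apart from the term containing $\beta_-'$. On
$[-2,2]^d\x[-\frac12,\frac12]$ and for $\tau$ near $\supp a_v$, our map now equals
$\ka_{a_v(\tau)}$ up to a homothety. So this is a lens of type $(c,A)$ over a ball slightly
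smaller than $B$. Doing this for all windows and all $v$, we obtain $z'$.
\end{proof}

For the general case we use the Smale--Hirsch theorem in its parametric, relative and
$C^0$-dense form, see \cite{Gromov} or \cite{EM-book}. Consider a smooth family of maps
from open subsets of $\R^{n-1}$ to $\R^n$, together with injective linear maps as formal
differentials. The theorem says that it can be deformed to a family of immersions with
their true differentials, by a deformation that is $C^0$-small on the maps. The
deformation can be kept constant near a closed subset of the total space near which the
family already has this form.

\begin{prop}\label{prop-lenses}
Let $(f,\Phi)$ be a formal solution on a foliated manifold $(M,F)$ which is holonomic near
a closed set $K$. Let $C\subset M$ be compact and let $\mathcal U$ be an open covering of
$C$. Then $(f,\Phi)$ is homotopic, relative to a neighborhood of $K$, to a formal solution
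with finitely many pairwise disjoint lenses such that the following hold. Each lens is
disjoint from $K$ and contained in a member of $\mathcal U$. On a neighborhood of the union
of $K$, $C$ and the lenses, the formal solution is holonomic outside of the lenses.
\end{prop}

\begin{proof}
Cover $C$ by finitely many compact sets, each of which lies in a foliation chart inside a
member of $\mathcal U$ on which $f$ has values in $\R^n$ in some flat trivialization. All
changes of $f$ will be $C^0$-small, so the last property persists near these compact sets.
We treat them one by one, adding to $K$ the sets already treated and the lenses already
created. So we may assume that $C$ lies in a chart with coordinates
$(x,t,\tau)\in\R^d\x\R\x\R^k$, in which $f$ is a map $u$ to $\R^n$. Let $C'$ be a compact
neighborhood of $C$ in the chart. All changes below take place outside of $K$.

By the Smale--Hirsch theorem with parameters $(t,\tau)$, we can arrange that near $C'$ and
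outside of $K$, the map $\Phi$ agrees with $du$ in the $x$-directions. Then the
\textit{slices} $u(\cdot,t,\tau)$ are immersed hypersurfaces. Let $\nu$ be their unit normal
on the side of $\Phi(\partial_t)$. The vectors on this side form a convex set. Hence $\Phi$
can be carried along with any regular homotopy of the slices, and it can be deformed to
$du$ wherever $\langle\partial_tu,\nu\rangle>0$. Let $\Sigma$ be the compact set of points
of $C'\setminus K$ at which this inequality fails.

Near a point of $\Sigma$ there is an $A\in\mathcal A$ such that $t$, $\tau$ and the first
$d$ components $y$ of $A^{-1}u$ are coordinates, $u=A(y,z)$ with $|\partial_yz|<\delta$,
and the inequality reads $\partial_tz>0$. Cover $\Sigma$ by the interiors of finitely many
boxes $\Pi_i$ in such coordinates. We take them disjoint from $K$ and so small that those
which meet $C$ lie in $\Int C'$. Choose functions $\chi_i\geq0$ supported in $\Int\Pi_i$
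whose sum equals $1$ near $\Sigma$, and a constant $\Lambda>|\partial_tu|$. Replace $u$ by
$$
u'=u+\sum_i\chi_i\,\sigma_i(t)\,\nu .
$$
Here $\sigma_i$ is a $C^0$-small sawtooth function with $\sigma_i'=\Lambda$ outside of
finitely many short closed intervals, and all these intervals, for all $i$, are pairwise
disjoint.

If the $\sigma_i$ are small enough, then the slices of $u'$ are $C^1$-close to those of
$u$. So the boxes $\Pi_i$ and the bounds on the slopes persist after a small change of
coordinates. Moreover, on $C'\setminus K$ the inequality can fail for $u'$ only at points of
some $\supp\chi_i$ for which $t$ lies in one of the intervals of $\sigma_i$. For each $i$
such that $\supp\chi_i$ meets $C$, we restrict $\Pi_i$ to slight enlargements of these
intervals. This gives finitely many disjoint boxes which satisfy the assumptions of Lemma
\ref{lem-graph} and contain all points near $C$ and outside of $K$ at which the inequality
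fails. We apply the lemma to each of them. The linear homotopy from $z$ to $z'$ is a
regular homotopy of the slices, so we can deform $\Phi$ to the required form.
\end{proof}

\section{Removing the singularities}\label{3}

Up to \S\ref{3.4} we only work with the model $G=H$. When we say that two homothety
structures are homotopic, we refer to their underlying frames.

\subsection{Sites}\label{3.1}
Let $u_\tau:Y\to\R^n$ be a smooth family of immersions of an $n$-manifold, and fix a type.
A \textit{placement} is a smooth family of embeddings $e_\tau$ of a neighborhood of $Z_1$
into $Y$ such that $h_\tau=u_\tau\circ e_\tau$ is a homothety. It is determined by the
centers $e_\tau(0)$ and the scale factors of the $h_\tau$. For given centers, all
sufficiently small scale factors are possible. To \textit{plant} $w_r$ means to replace
$u_\tau$ by $h_\tau\circ w_r\circ e_\tau^{-1}$ on the image of $e_\tau$. By (b), the result
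is an immersion outside of $e_\tau(\Int U)$.

Now suppose that the family $u_\tau$ has a lens of the given type, with function $a$.
Suppose that the centers equal $0\in Z$ for $\tau$ near $\supp a$, and that otherwise they
are points at which $u_\tau$ is an immersion. By (d), we can choose the scale factors in
such a way that $e_\tau$ is a placement for $\tau\notin\supp a$ and is the inclusion into
$Z$ for $\tau$ near $\supp a$. We extend $a$ by zero and replace $u_\tau$ on the image of
$e_\tau$ by
$$
h_\tau\circ\hat\ka_{a(\tau)}\circ e_\tau^{-1},
$$
where near $\supp a$ the homothety $h_\tau$ is determined by
$u_\tau=h_\tau\circ\ka_{a(\tau)}$. By (c), we obtain a smooth family in which the
singularities of the lens have disappeared outside of $e_\tau(\Int U)$. Near
$e_\tau(\partial U)$ it equals $h_\tau\circ w_1\circ e_\tau^{-1}$ for \textit{all} $\tau$. We
say that the lens has been \textit{absorbed}.

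\begin{definition}\label{def-site}
A \textit{site} of type $j$ over $B$ in a homothety structure is a foliated embedding of
$(Z\setminus\Int U)\x B$ on whose image $w_1$ is a chart. A site and a lens over $B$ are
\textit{joined} if they are disjoint and there is an embedded family of arcs $[0,1]\x B$,
each contained in a leaf, which leads from the bottom of the lens to the bottom of the site,
meets them only in its end points, and lies in the holonomic region.
\end{definition}

The point of the definition is that the homothety structure continues beyond
$\partial U\x B$ without singularities. We will construct sites in \S\ref{3.2}.

\begin{lemma}\label{lem-fill}
Suppose that a lens is joined to a site of the same type. Then there is a homothety
structure on the union of the lens, the site and a thin neighborhood of the arcs, which
agrees with the given one near the boundary of this union. Its frame is homotopic, relative
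to the boundary, to the frame of the given formal solution.
\end{lemma}

\begin{proof}
The union has the form $(Y\setminus\Int U)\x B$, where $Y$ consists of two copies of $Z$
connected by a tube. Continuing the chart on the lens along the arcs, we get a family of
maps $Y\setminus\Int U\to\R^n$ which equals $w_1$ on the site, up to homotheties. So it is
obtained by planting $w_1$ in a family $u_\tau:Y\to\R^n$ whose only singularity is the lens.

We keep this placement for $\tau$ near $\partial B$. Using nested cutoff functions between
$\partial B$ and $\supp a$, we first shrink it, which is possible by (d). Next we move its
center through the tube to the center of the lens. Finally we enlarge it and absorb the
lens. The new family of embeddings is obtained from the old one by an isotopy of $Y\x B$
along the leaves with support in the interior. Pulling back by this isotopy, we get a
family of immersions of $Y\setminus\Int U$. It is unchanged near $\partial Y$ and for $\tau$
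near $\partial B$, and near $\partial U$ it has only changed by homotheties. This defines
the required structure.

To compare the frames, consider a square with coordinates $(b,r)\in[0,1]^2$. The first
coordinate means that $a$ is replaced by $ba$. For $r=0$, we take the frame of the resulting
formal solution with the original placement. For $b=0$ there is no singularity, and we let
$r$ parametrize a path from the old placement to the new one. For $r=1$, we take the frame
obtained by absorbing the lens. This gives frames on three sides of the square, and near the
boundary of $(Y\setminus\Int U)\x B$ they depend only on $b$. The three sides form a
deformation retract of the square. By the homotopy extension property, the family extends to
the square with these boundary values. The side $b=1$ is the required homotopy.
\end{proof}

\subsection{Branched boxes}\label{3.2}
We now describe the foliated pieces in which sites can be created.

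\begin{definition}\label{def-box}
Let $N'\geq N$. Let $\lambda_1,\dots,\lambda_N:B\to\Int B$ be embeddings with disjoint
images. Let $g_1^\tau,\dots,g_{N'}^\tau$ be homotheties that depend smoothly on $\tau\in B$,
such that the balls $g_i^\tau(U)$ are disjoint and lie in $\Int U$. The \textit{branched
box} with \textit{return maps} $\lambda_i$ is obtained from
$$
\textstyle\{(y,\tau)\in U\x B:y\notin\bigcup_ig_i^\tau(\Int U)\}
$$
by identifying $(g_i^\tau(y),\tau)$ with $(y,\lambda_i(\tau))$ for $y\in\partial U$ and
$i\leq N$. It is foliated by $\tau=\mathrm{const}$, and $y$ defines a homothety structure on
it.
\end{definition}

The leaves of a branched box are infinite trees of balls with holes. The holes with $i>N$
are not glued to anything and form part of the boundary.

\begin{prop}\label{prop-box}
There is a number $N$, depending only on $n$, with the following property. Let $Q$ be a
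branched box with $N$ return maps, and let $B_0\subset\Int B$ be a closed ball that is
disjoint from their images. Then there is a homothety structure on the foliated manifold
$Q$, equal to the given one near $\partial Q$ and homotopic to it relative to $\partial Q$,
whose part over $B_0$ is obtained from $U\x B_0$ by planting. This part contains disjoint
sites of all types over $B_0$, each of which is connected to $\partial U\x B_0$ by a family
of arcs in the leaves that avoids the others.
\end{prop}

\begin{proof}
\textbf{Step 1: Decompose each type into lenses}: Fix a type $j$ and extend the path $w^j_r$
constantly to $r\in\R$. View it as a map on $\R^n\x\R$, foliated by $r=\mathrm{const}$. It
is an immersion along the leaves near the set $K$ of all $(y,r)$ with $y\notin\Int U$ or
$r\leq1/4$. By the homotopy extension property, its differential near $K$ extends to a
formal solution. By Proposition \ref{prop-lenses} for $C=U\x[0,1]$, we get a family
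$u^j_r:U\to\R^n$, $r\in[0,1]$, whose only singularities are finitely many lenses. It equals
$w_r^j$ near $\partial U$, and it is the identity for $r\leq1/4$.

There are only finitely many types. So we can choose $N$ and types $j(1),\dots,j(N)$ such
that each type occurs in this list at least once, and at least as often as among the lenses
of any one of the families $u^j$. For $N<i\leq N'$ we agree that $w^{j(i)}_r=\id$.

\textbf{Step 2: Absorb the lenses}: Fix homotheties $g_1,\dots,g_{N'}$ that map a large
ball, which contains the sets $Z$ of all types, to disjoint subsets of $\Int U$. Put
$R=U\setminus\bigcup_ig_i(\Int U)$. Let $v^0_r:R\to\R^n$ be the immersion obtained from the
identity by planting $w_r^{j(i)}$ with the placement $g_i$, for all $i$. Thus $v^0_0=\id$.

For a type $j$, choose $N'$ disjoint curves $r\mapsto(x_i(r),r)$ in $\Int U\x[0,1]$ as
follows. For each lens of $u^j$, the part of its core over $[0,1]$ lies on a curve for which
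$i\leq N$ and $j(i)$ is the type of the lens. Different lenses use different curves, and
otherwise the curves avoid the lenses. This is possible by general position, since
$n+1\geq3$. Along the $i$th curve we plant $w_1^{j(i)}$, absorbing the corresponding lens if
there is one. Configuration spaces of points in $\Int U$ are connected, so we can use the
interval $0\leq r\leq1/4$ to arrange that the placements equal $g_i$ near $r=0$. By isotopy
extension, we identify the complements of the placed balls with $R$. We obtain a smooth
family of immersions $v^j_r:R\to\R^n$ such that $v^j_0=v^0_1$ and, near $\partial U$,
\begin{equation}\label{germs}
v^j_r=w^j_r,\qquad v^j_r\circ g_i\in H\circ w_1^{j(i)},\qquad
v^0_r=\id,\qquad v^0_r\circ g_i\in H\circ w_r^{j(i)} .
\end{equation}

\textbf{Step 3: Assemble the structure}: Choose $\chi:B\to[0,1]$ with support in $\Int B$
that equals $1$ near $B_0$ and near all $\lambda_i(B)$. Since $B$ is contractible, we can
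deform the families $g_i^\tau$, relative to a neighborhood of $\partial B$ and keeping the
balls disjoint, until $g_i^\tau=g_i$ near $\supp\chi$. By isotopy extension, this amounts to
a deformation of the homothety structure on $Q$ relative to $\partial Q$. After this
deformation, we keep the chart $u_\tau(y)=y$ for $\tau\notin\supp\chi$, and otherwise put
\begin{equation}\label{assemble}
u_\tau=v^0_{\chi(\tau)}\quad\text{for }\tau\notin\textstyle\bigcup_i\lambda_i(B),
\qquad\qquad u_{\lambda_i(\tau)}=v^{j(i)}_{\chi(\tau)}\quad\text{for }\tau\in B .
\end{equation}
This is smooth, since both formulae give $v^0_1$ near $\lambda_i(\partial B)$.

We claim that for all $\tau\in B$, the map $u_\tau\circ g_i^\tau$ agrees near $\partial U$
with $w^{j(i)}_{\chi(\tau)}$ up to a homothety. If $\tau$ is not in the image of a return
map, then this is the last condition in \eqref{germs}. Otherwise $\chi(\tau)=1$, and it is
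the second condition. On the other hand, $u_{\lambda_i(\tau)}=w^{j(i)}_{\chi(\tau)}$ near
$\partial U$. So the immersions $u_\tau$ match up to homotheties along all identifications,
and they define a homothety structure on $Q$. It is unchanged near $\partial Q$. Over $B_0$
it is given by $v^0_1$, which provides the sites and the arcs.

\textbf{Step 4: Compare the frames}: For each type $j$, attach the frame defined by
$v^0_{r'}$ to the point $(0,r')$ of the unit square, and the frame defined by $v^j_r$ to the
point $(r,1)$. By the homotopy extension property, this extends to a family of frames on $R$
parametrized by the square, such that the frame at $(r,r')$ is defined by $w^j_r$ near
$\partial U$ and by $w^{j(i)}_{r'}\circ g_i^{-1}$ near $g_i(\partial U)$. The two formulae in
\eqref{assemble} correspond to the points $(0,\chi(\tau))$ and $(\chi(\tau),1)$. If we
multiply these points by a common factor in $[0,1]$, then the frames still match along the
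identifications. This is a homotopy to the original frame, relative to $\partial Q$.
\end{proof}

\subsection{Plugs}\label{3.3}
For a manifold $T$, we call the foliation of $\R^n\x T$ by $\R^n\x\{\tau\}$, with the
obvious homothety structure, the \textit{standard structure}.

\begin{prop}\label{prop-plug}
Let $T=\R^k$ with $k\geq2$, or let $T=S^1$ and $n\geq4$. Let $B_0\subset T$ be a closed ball
and let $j$ be a type. Then there is a foliation of $\R^n\x T$ with a homothety structure,
which is standard outside of a compact set and is homotopic to the standard structure by a
compactly supported homotopy. It contains a site of type $j$ over $B_0$, whose bottom is
connected to $\{y_0\}\x B_0$ by an embedded family of arcs in the leaves. Here $|y_0|$ can be
taken arbitrarily large.
\end{prop}

\begin{proof}[Proof for $T=\R^k$]
Fix $p\in\R^n$ and write $y=p+e^{-t}\vartheta$ with $\vartheta\in S^{n-1}$. Let $\xi$ be a
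nowhere vanishing vector field on $\R\x\R^k$ that equals $\partial_t$ outside of a compact
set. The products of $S^{n-1}$ with the orbits of $\xi$ define a foliation, which extends to
$\R^n\x\R^k$. If $t'$ is a local function with $\xi\cdot t'=1$, then we use
$e^{-t'}\vartheta$ as a chart. Two such charts differ by a dilation that is locally constant
along the leaves. So we get a homothety structure, which is standard wherever
$\xi=\partial_t$. Its frame maps $v\in\R^n$ to
$$
-\langle v,\vartheta\rangle\xi+(v-\langle v,\vartheta\rangle\vartheta),
$$
where the second summand is tangent to $S^{n-1}$. Hence a compactly supported homotopy from
$\xi$ to $\partial_t$ through nowhere vanishing fields gives a homotopy to the standard
structure.

We perform $N$ such modifications with disjoint supports, with $N$ as in Proposition
\ref{prop-box}. Choose a ball $B$ with $B_0\subset\Int B$. Since $k\geq2$, there are disjoint
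connected open sets $W_1,\dots,W_N\subset\R^k\setminus B_0$ such that $W_i$ contains a closed
ball $B_i\subset\Int B$ and an open ball $E_i$ at positive distance from $B$. Let $B^+$ be an
open ball containing $B$ that misses all $E_i$. Choose points $p_i$ and $\varrho>0$ such that
the balls $|y-p_i|\leq2\varrho$ are disjoint and lie in $\Int U$. Writing $r_i=|y-p_i|$, put
\begin{align*}
\Omega_i={}&\{\varrho<r_i<2\varrho,\ \tau\in B^+\cup W_i\}\ \cup\
\{\varrho<r_i<4,\ \tau\in E_i\}\\
&\cup\ \{3<r_i<4,\ \tau\in W_i\}.
\end{align*}
These sets are pairwise disjoint. Using $p=p_i$, we view $\Omega_i$ as a connected open subset
of $\R\x\R^k$.

There is an embedding of $[0,1]\x B$ that starts with $\{r_i=2\varrho\}\x B$, runs through
$\Omega_i$, and ends with $\{r_i=3\}\x B_i$, such that the derivative along $[0,1]$ equals
$\partial_t$ near both ends. To obtain it, shrink the cross section near the two ends and
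connect them by a tubular neighborhood of an arc. The embedding induces a diffeomorphism
$\lambda_i:B\to B_i$. Define $\xi$ on its image as the derivative along $[0,1]$. Since
$\pi_1(S^k)=0$, this field is homotopic to $\partial_t$ relative to a neighborhood of the
ends. By homotopy extension, it extends to a nowhere vanishing field that is homotopic to
$\partial_t$ with compact support in $\Omega_i$.

After all $N$ modifications, the set $\{y\in U:r_i\geq2\varrho\text{ for all }i\}\x B$ is
still standard. The leaf through its slice over $\tau$ continues beyond $r_i=2\varrho$ as a
round annulus. This arrives at $r_i=3$ over $\lambda_i(\tau)$ and continues through the
standard region to $\partial U\x\{\lambda_i(\tau)\}$. So we have produced an embedded branched
box with return maps $\lambda_i$ and $g_i^\tau(y)=p_i+\frac{2\varrho}{3e}(y-p_i)$. Since the
structure is standard on $(\R^n\setminus\Int U)\x B_0$, the result follows from Proposition
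\ref{prop-box}.
\end{proof}

\subsection{Plugs in codimension one}\label{3.4}
The disjoint sets $\Omega_i$ do not exist for $k=1$. Instead, we find a branched box in
Hirsch's foliation \cite{Hirsch} and transplant it by a surgery which does not change the
ambient manifold.

\begin{proof}[Proof of Proposition \ref{prop-plug} for $T=S^1$]
We write $S^1=\R/\Z$. Since we can reparametrize $S^1$, it suffices to prove the result for
one interval.

\textbf{Step 1: Find a branched box in Hirsch's foliation}: View $\mathbb C$ as a subspace of
$\R^n$ and consider the embedding
$$
e:U\x S^1\to\Int U\x S^1,\qquad e(y,\tau)=(\tfrac14y+\tfrac12e^{2\pi i\tau},2\tau).
$$
Remove the interior of its image from $U\x S^1$ and identify the two boundary components via
$e$. This gives a closed foliated manifold $W$, on which $y$ defines a homothety structure.
The piece over $\tau$ is a ball with two holes. To these the pieces over $b_0(\tau)=\tau/2$ and
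$b_1(\tau)=(\tau+1)/2$ are attached.

Fix $0<\ep<2^{-N-2}$ and put $B=[\frac12+\ep,\frac34-\ep]$. The intervals $b_0^i(B)$ for
$0\leq i\leq N$ are pairwise disjoint. For $1\leq i\leq N$, the maps $\lambda_i=b_1b_0^i$ embed
$B$ into $\Int B$ with disjoint images, which lie to the left of $\frac{11}{16}$. The intervals
$b_1(B)$ and $b_0^{N+1}(B)$ meet none of the former intervals. Hence the pieces over
$\bigcup_{i=0}^Nb_0^i(B)$ form an embedded branched box $Q\subset W$ with $N'=N+2$. We will
apply Proposition \ref{prop-box} to $Q$ and the interval
$B_*=[\frac{11}{16},\frac{11+\ep}{16}]$.

For $\tau\in(0,\ep)$ and $L\geq0$, apply $b_0$ successively $L$ times, and then $b_1$, $b_1$,
$b_0$ and $b_1$. This describes a path in a leaf which ends in the piece over
\begin{equation}\label{address}
\tfrac{11}{16}+2^{-L-4}\tau\in B_* .
\end{equation}
The earlier pieces lie over $(0,\ep)$, $(\frac12,\frac12+\frac\ep2)$,
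$(\frac34,\frac34+\frac\ep4)$ and $(\frac38,\frac38+\frac\ep8)$, so they do not belong to $Q$.

Next, fix $\tau_0\in(0,\ep)$. Start on $\partial U\x\{\tau_0/2\}$ and move to the boundary of
the hole corresponding to $b_0$, while increasing $\tau$ to $\tau_0$. In this way we get a
closed transversal $\Gamma\subset W\setminus Q$ that crosses $\partial U\x S^1$ once. Let $V$ be
the complement in $W$ of a thin open tube around $\Gamma$ that is foliated by discs.

\textbf{Step 2: Show that surgery on $\Gamma$ gives a sphere}: The manifold $W$ is obtained from
$S^n\x S^1$ by removing tubes around two circles of degrees one and two, and identifying their
boundaries. So it bounds the manifold obtained from $D^{n+1}\x S^1$ by attaching
$[0,1]\x U\x S^1$ along these tubes. This manifold has one $0$-handle, two $1$-handles $x_1$ and
$x_2$, and one $2$-handle, which is attached along $x_2x_1x_2^{-1}x_1^{-2}$. The curve $\Gamma$
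represents a word that contains $x_2$ exactly once. In dimension $n+1\geq5$, homotopic embedded
circles are isotopic. Hence a $2$-handle attached along $\Gamma$ cancels $x_2$. The other
$2$-handle is then attached along $x_1^{-1}$ and cancels $x_1$. The result is a ball, and
therefore
\begin{equation}\label{sphere}
V\cup(S^{n-1}\x D^2)\cong S^{n+1}.
\end{equation}
By Alexander duality, $V$ has the homology of a circle. The group $H_1(V)$ is generated by a
loop that crosses $\partial U\x S^1$ once.

\textbf{Step 3: Insert $V$ into $\R^n\x S^1$}: We first claim that for a co-oriented minimal
foliation of codimension one on $S^n\x S^1$, each element of the fundamental group is
represented by a positive closed transversal.

Suppose that there is no null-homotopic closed transversal. By results of Plante \cite{Plante},
the growth of the leaves is then dominated by that of the fundamental group, and a leaf of
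subexponential growth gives rise to a holonomy invariant measure. By minimality, this measure has
full support and no atoms. It defines a continuous, non-constant function on the universal
covering, which is constant on the leaves and changes by a constant $c$ under the generating deck
transformation. This descends to a continuous map $S^n\x S^1\to\R/c\Z$ which is non-constant and
constant on the leaves, contradicting minimality.

So there is a closed transversal in the universal covering, and by minimality every leaf of the
covering meets one. Call two points of the covering equivalent if each can be reached from the
other by a positive transversal path. The equivalence classes are then open, so there is only
one. This proves the claim.

Let $N_1\subset S^n\x S^1$ be the product of a small disc with $S^1$. Let $N_0\cong U\x S^1$ be a
standard unknotted tube in a ball $\Delta$ that is disjoint from $N_1$. By Meigniez's theorem and
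the claim, followed by an isotopy, each homotopy class of co-oriented hyperplane fields contains a
minimal foliation whose restrictions to $N_0$ and $N_1$ are the foliations by discs. Now replace
$N_0$ by $V$. The foliations fit together. By \eqref{sphere}, this turns $\Delta$ into
$\Delta\#S^{n+1}$, which we identify with $\Delta$ relative to the boundary. So we get a new
foliation $F$ on $S^n\x S^1$.

To control its homotopy class, fix a co-oriented hyperplane field on $\Delta$ which is tangent to
the discs in $N_0$. Since $\pi_2(S^n)=0$, any field that is tangent to these discs is homotopic,
relative to $N_0$, to one that restricts to the fixed field on $\Delta$. The surgery replaces the
fixed field by another fixed field with the same boundary values. Hence it acts on homotopy
classes as a fixed element of $\pi_{n+1}(S^n)$, and thus bijectively. So we can choose the initial
class in such a way that $F$ is homotopic to the product foliation. Since
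$\pi_1(S^n)=\pi_2(S^n)=0$, the homotopy can be taken relative to $N_1$. Removing the core of $N_1$,
we view $F$ as a foliation of $\R^n\x S^1$ which is homotopic to the standard one with compact
support.

\textbf{Step 4: Construct a formal solution}: Carrying the standard frame along the homotopy, we
obtain a frame of $F$. On $V$, it differs from the frame of the homothety structure of $W$ by a map
$V\to GL(n,\R)$. Composing the charts of $W$ with a reflection if necessary, we may assume that the
map has values in $GL^+(n,\R)$. This is a connected group and $V$ has the homology of a circle. So
by obstruction theory, the homotopy class of the map is determined by its value in
$\pi_1(SO(n))=\Z/2$ on the generator of $H_1(V)$.

If this value is non-zero, then we pull back the homothety structure of $W$ by the diffeomorphism
$(y,\tau)\mapsto(A(|y|)y,\tau)$. Here $A$ is a non-trivial loop in $SO(n-1)\subset SO(n)$, traversed
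in a thin collar of $\partial U$. Along the axis fixed by $SO(n-1)$ the frame changes by this loop,
so the value becomes zero. After either modification, $Q$ is still a branched box with the same
return maps. We now apply Proposition \ref{prop-box} to $Q$ and $B_*$, which does not affect the
homotopy class of the frame.

The resulting homothety structure of $W$ defines a principal $H$-bundle with a flat partial
connection. This has a flat trivialization on the tube around $\Gamma$, since $H$ is connected. So
its restriction to $V$ extends trivially to $\R^n\x S^1$. The associated bundle $E$ has contractible
fibers, and the two frames are homotopic on $V$. Hence there is a formal solution which is standard
outside of a compact set, defines our homothety structure near $V$, and whose frame is homotopic to
the standard one with compact support.

\textbf{Step 5: Remove the lenses}: Fix a short transversal arc $J\subset\partial V$ that lies over a
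compact subinterval of $(0,\ep)$. The foliation we started from in Step 3 is minimal, and paths in
its leaves can be led around the discs of $N_0$ and the core of $N_1$. Hence each point outside of
$\Int V$ lies in a foliation chart whose transversal is mapped into $J$ by the holonomy along a path
outside of $\Int V$. We apply Proposition \ref{prop-lenses} to the covering by these charts, relative
to $V$ and to the complement of a compact set. We get finitely many lenses, outside of which the
formal solution is holonomic.

For each lens, there is a family of paths in the leaves from its bottom to $J$. We continue it as in
Step 1 to the pieces over $B_*$, and then to the site of the type of the lens. We do the same for one
short transversal arc $\{y_0\}\x B_0$ in the standard region and the site of type $j$. By
\eqref{address}, we can choose the numbers $L$ in such a way that these finitely many families arrive
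over pairwise disjoint subintervals of $B_*$.

Each family is a map from a square, whose derivative in the parameter direction is transversal to $F$.
The pairs of points that are mapped to the same plaque of a foliation chart form a set of dimension
three, and $n\geq4$. So after a perturbation along the leaves, the families are disjoint embeddings. In
the same way we make them avoid the lenses, except for their starting points. Now each lens is joined to
its own site, and we remove it by Lemma \ref{lem-fill}. The last site and its family of arcs are not
affected. Prolonging these arcs in the standard region completes the proof.
\end{proof}

\subsection{Proof of the existence theorem}\label{3.5}
It remains to combine Proposition \ref{prop-lenses} with the plugs.

\begin{proof}[Proof of Theorem \ref{main}]
Fix a flat partial connection on $\mathcal G_0\x_{G_0}G$. The base point of $X$ defines a section $f$ of
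$E=\mathcal G_0\x_{G_0}X$, along which the vertical bundle is $\mathcal G_0\x_{G_0}\R^n\cong F$. This is a
formal solution that induces $\mathcal G_0$. By Proposition \ref{prop-lenses}, we may assume that it is
holonomic outside of finitely many disjoint lenses. Near a lens $Z\x B$, the flat trivialization from
Definition \ref{def-lens} makes it into a formal solution for the model $H$. Choose a transversal copy of
$B$ just below the bottom of the lens.

If $k\geq2$, we extend this copy to a slightly larger open ball $T\cong\R^k$. The given chart, composed with
translations, identifies a neighborhood of $T$ with the product of a small ball in $\R^n$ and $T$, endowed
with the standard structure.

If $k=1$, then tautness and connectedness imply that any two points of $M$ are connected by a positive
transversal path. So the copy of $B$ extends to a closed transversal. Since $P$ has finitely many components,
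the principal $P$-bundle defined by $f$ becomes trivial along this curve if we run through it several times.
By general position, we may then take it to be an embedded circle $T$ which contains the copy of $B$ and avoids
all lenses and the circles chosen for other lenses. A section of the $P$-bundle along $T$ is a smooth family of
charts on the leaves, centered at the points of $T$. We choose it to extend the given chart, composed with
translations, along $B$. This identifies a thin tube around $T$ with the product of a small ball and $S^1$,
endowed with the flat partial structure induced by the standard structure.

In both cases, we shrink the plug from Proposition \ref{prop-plug} by a dilation of $\R^n$ and insert it into
this neighborhood, using the type of the lens and $B_0=B$. This changes the foliation, but not the homotopy
class of the partial $G_0$-structure, and it creates no singularities. The lens is now joined to a site of its
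type, and we remove it by Lemma \ref{lem-fill}. The modifications for different lenses have disjoint supports.
The result is a flat partial structure on all of $M$ in the given homotopy class.
\end{proof}

\begin{remark}\label{rem}
(1) The foliation cannot be kept fixed in Theorem \ref{main}. For instance, the product foliation with leaves
$S^3\x S^3$ on $S^3\x S^3\x S^k$ has trivial tangent bundle, but its leaves are not conformally flat by
\cite{Kuiper}. For the same reason, the theorem fails for $k=0$.

(2) For an AHS-pair, the results of \cite{CW} apply to the structures constructed here. So every finite
dimensional representation of $G$ gives rise to a partial BGG complex on $M$, which computes the cohomology of
the leafwise de Rham complex twisted by the corresponding partial tractor bundle.

(3) We have not treated codimension one for $n=2$ and $n=3$. Moreover, if the $G$-bundle is non-trivial, then
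the theorem does not decide whether there is a foliation along which it admits a flat partial connection. This
is analogous to the existence of a Haefliger structure, which is a hypothesis in the general form of Thurston's
theorem.
\end{remark}

\end{document}
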